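# A monotonicity formula for Ricci flows coming out of cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a monotonicity formula for Ricci flows coming out of a cone with smooth link. It is built from a pointwise form of J.-F. Li's functional $\mathcal W_e$, and it requires no sign condition on the curvature. We deduce that all smooth blow-down limits of such a flow are expanding gradient solitons. The same holds for blow-up limits at the vertex, under a volume bound there. In particular, expanding breathers and expanding solitons coming out of such cones are gradient solitons.

## 1. Introduction

Let $(M^n,g(t))$, $t>0$, be a solution to the Ricci flow. For closed $M$, Li [L] considered the functional
$$\mathcal W_e=t^2\int_M\Big(R+\frac n{2t}+\Delta f\Big)e^{-f}d\mu ,$$
a relative of the entropies of Perelman [P] and Feldman–Ilmanen–Ni [FIN]. When $e^{-f}$ solves the conjugate heat equation, he obtained
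$$\frac d{dt}\mathcal W_e=2t^2\int_M\Big|Rc+\nabla^2f+\frac g{2t}\Big|^2e^{-f}d\mu .$$
He then excluded nontrivial expanding breathers in two steps. Monotonicity and scaling give $\mathcal W_e$ a sign. The normalized volume $t^{-n/2}\operatorname{Vol}$ returns to its initial value after one period, and this forces equality.

On noncompact manifolds the conclusion is false: Topping [T] constructed nontrivial expanding breathers in every dimension. The noncompact flows of most interest here are those that resolve a conical singularity. Let $(\Sigma^{n-1},g_\Sigma)$ be a closed Riemannian manifold, and put
$$\mathcal C=(0,\infty)\times\Sigma,\qquad \gamma=dr^2+r^2g_\Sigma .$$

**Definition 1.1.** Let $(M,g(t))$, $0<t<T\le\infty$, be a connected complete Ricci flow whose curvature is bounded on compact time intervals. It *comes out of* $\mathcal C$ if $\mathcal C$ is identified with an open subset of $M$ in such a way that:

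1. the function $r$, extended by zero, is continuous and proper on $M$;
2. $g(t)\to\gamma$ in $C^\infty_{loc}(\mathcal C)$ as $t\to0$.

We call a flow a *gradient expander* if $Rc+\nabla^2f+g/2t=0$ for some smooth function $f(x,t)$. Since the work of Feldman–Ilmanen–Knopf [FIK], expanders have been the expected models for flows out of cones. A cone may admit several of them [AK], so the natural problem is an asymptotic one.

> *Is a Ricci flow coming out of a cone modelled on gradient expanders as $t\to0$ and as $t\to\infty$? In particular, must a breather or a soliton coming out of a cone be a gradient expander?*

Positive answers are known under curvature positivity. Expanders were obtained from nonnegatively curved cones by Schulze–Simon [SS] and Deruelle [D], and from weakly PIC1 cones by Chan–Lee–Peachey [CLP]. Flower–Lee–Schulze [FLS] recently proved uniqueness for flows with nonnegative sectional curvature and scale-invariant bounds. Cheng–Zhang [CZ] proved a no expanding breather theorem under weak PIC2 or nonnegative bisectional curvature.

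Two further results are close to our problem. Deruelle–Schulze [DS] defined the relative entropy of two gradient expanders with the same cone. Bamler–Chen [BC] showed that the gradient property persists in the families of asymptotically conical solitons used in their degree theory. To our knowledge, the problem has been open for general curvature.

We answer it by carrying out Li's two steps pointwise. Write $\Box=\partial_t-\Delta$, and for a function $\psi$ set
$$
\begin{aligned}
E&=t\,Rc+\tfrac12g-\nabla^2\psi,\\
Z&=t^2R-2t\Delta\psi-|\nabla\psi|^2+\tfrac n2t+\psi,\\
U&=t^{-n/2}e^{\psi/t}.
\end{aligned}\tag{1.1}
$$
In section 2 we identify $Z-\psi$ as a density for $\mathcal W_e$. In section 3 we choose $\psi$ so that $Z\ge0$. The weighted volume $\int U\,d\mu$ is then formally decreasing, but it is infinite. In sections 4 and 5 we show that the conical end contributes only a bounded error, uniformly in time. This gives the main formula.

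**Theorem 1.2.** *There are constants $\Lambda$ and $C$, depending only on the cone, with the following property. Every flow coming out of $\mathcal C$ carries a solution of $\Box\psi=0$ with $|\psi-r^2/4|\le Ct$ for which*
$$Z\ge0,\qquad \Box Z=2|E|^2 .$$
*Moreover, if $v(t)=\int_{\{r\le\Lambda\sqrt t\}}U\,d\mu$, then for all $0<t_1<t_2<T$,*
$$\left|\,v(t_2)-v(t_1)+\int_{t_1}^{t_2}\!\!\int_M\frac{ZU}{t^2}\,d\mu\,dt\,\right|\le C.\tag{1.2}$$

In section 6 we apply (1.2) to the rescaled flows $g_\lambda(t)=\lambda^{-2}g(\lambda^2t)$.

**Theorem 1.3.** *Let $g(t)$ come out of $\mathcal C$. Assume one of the following:*

*(a) $T=\infty$ and $\lambda_i\to\infty$;*

*(b) $\lambda_i\to0$ and $\liminf_{t\to0}t^{-n/2}\operatorname{Vol}_{g(t)}\{r\le\Lambda\sqrt t\}<\infty$.*

*Let $p_i\in M$ be points with $r(p_i)/\lambda_i$ bounded. Then every smooth pointed limit of $(M,g_{\lambda_i}(t),p_i)$, complete or not, is a gradient expander.*

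*If $|Rm|\le A/t$ for some $A$ and $r(p_i)=\Lambda\lambda_i$, then a subsequence converges to a complete limit defined for all $t>0$.*

In section 7 we treat breathers. An *expanding breather* is a flow on $(0,\infty)$ with $g(\alpha t)=\alpha\Phi^*g(t)$ for some $\alpha>1$ and some diffeomorphism $\Phi$.

**Theorem 1.4.** *An expanding breather coming out of $\mathcal C$ is a gradient expander. In particular, every self-similar expanding flow coming out of $\mathcal C$ is a gradient expander.*

**Remark 1.5.** The volume condition in (b) holds if $|Rm|\le A/t$ and $\{r\le\Lambda\sqrt t\}$ has diameter $O(\sqrt t)$, by volume comparison. It also holds if $R$ is uniformly bounded below and no volume concentrates at the vertex as $t\to0$. We do not claim that the limits in Theorem 1.3 are independent of the sequence.

**Remark 1.6.** The evolution of $R+2\Delta h-|\nabla h|^2$ for a heat solution $h$ is known; see Streets [S] and the references there. The tensor $E$ is used in [CLP], where curvature positivity makes it vanish. The renormalization in section 5 is modelled on the relative entropies of [DS] and, for mean curvature flow, of Bernstein–Wang [BW]. The new points are the use of $Z\ge0$ to make the weighted volume monotone, and the uniform bound (1.2).

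Throughout, $\Box^*=-\partial_t-\Delta+R$ and $\delta_\lambda(r,\sigma)=(\lambda r,\sigma)$. In sections 3–5, the constants $C$, $C_k$ and those in $O(1)$ depend only on the cone and on $k$.

## 2. A pointwise form of the functional $\mathcal W_e$

If $M$ is closed and $\int e^{-f}d\mu=1$, integration by parts gives
$$\int_M(Z-\psi)e^{-f}d\mu=\mathcal W_e-\int_M|t\nabla f+\nabla\psi|^2e^{-f}d\mu .$$
Thus $\mathcal W_e$ is the supremum of the left side over $\psi$. The first identity below is the local statement behind its monotonicity.

**Proposition 2.1.** *If $\Box\psi=0$ along a Ricci flow, then*
$$\Box Z=2|E|^2,\qquad \Box^*U=t^{-2}ZU,\tag{2.1}$$
$$\partial_tE=\Delta_LE,\qquad \partial_t(\nabla\psi)=\nabla\operatorname{tr}E-2\operatorname{div}E,\tag{2.2}$$
$$\nabla Z=2t\operatorname{div}E+2E(\nabla\psi).\tag{2.3}$$
*Here $\Delta_L$ is the Lichnerowicz Laplacian and $\nabla\psi$ is regarded as a vector field.*

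*Proof.* We have
$$\Box R=2|Rc|^2,\qquad \Box\Delta\psi=2\langle Rc,\nabla^2\psi\rangle,\qquad \Box|\nabla\psi|^2=-2|\nabla^2\psi|^2.$$
Hence
$$\Box Z=2t^2|Rc|^2+2tR-4t\langle Rc,\nabla^2\psi\rangle-2\Delta\psi+2|\nabla^2\psi|^2+\tfrac n2=2|E|^2 .$$
Direct differentiation gives
$$\frac{\Box^*U}U=R+\frac n{2t}-\frac{2\Delta\psi}t+\frac{\psi-|\nabla\psi|^2}{t^2}=\frac Z{t^2}.$$

Both $Rc$ and $\nabla^2\psi$ are annihilated by $\partial_t-\Delta_L$; see [CLN, Chapter 2]. Since $(\partial_t-\Delta_L)g=-2Rc$, so is $E$.

The remaining two identities follow from $\partial_t(\nabla\psi)=\nabla\Delta\psi+2Rc(\nabla\psi)$ and
$$\operatorname{div}E=\tfrac t2\nabla R-\nabla\Delta\psi-Rc(\nabla\psi).\qquad\square$$

## 3. A potential function on flows out of cones

From now on $g(t)$ comes out of $\mathcal C$.

**Lemma 3.1.** *There is $\Lambda\ge1$, depending only on the cone, such that on $\{r\ge\Lambda\sqrt t/3\}$ we have $\frac12\gamma\le g(t)\le2\gamma$ and*
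$$|\nabla^kRm|\le C_kr^{-2-k},\qquad |\nabla_\gamma^k(g(t)-\gamma)|_\gamma\le C_k\,t\,r^{-2-k}.\tag{3.1}$$

*Proof.* We use Perelman's pseudolocality theorem in the form proved by Lu [Lu]. For each $v_0>0$ there is $\epsilon_0>0$ with the following property. Suppose a complete flow of bounded curvature initially satisfies $|Rm|\le r_0^{-2}$ on $B(x,r_0)$ and $\operatorname{Vol}B(x,r_0)\ge v_0r_0^n$. Then $|Rm|(x,\cdot)\le(\epsilon_0r_0)^{-2}$ for time $(\epsilon_0r_0)^2$, as long as the flow exists.

Apply this at $x\in\mathcal C$, with $r_0$ a small fixed multiple of $r(x)$ and with starting times tending to zero. We obtain $|Rm|\le Cr^{-2}$ for $t\le r^2/C$.

Shi's local estimates with initial derivative bounds [MT, Theorem 3.29] now give the first estimate in (3.1), after shrinking the region. Integrating $\partial_tg=-2Rc$ and its derivatives gives the second. Finally, enlarge $\Lambda$ to obtain $\frac12\gamma\le g\le2\gamma$. $\square$

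**Proposition 3.2.** *There is a smooth solution of $\Box\psi=0$ on $M\times(0,T)$ such that $|\psi-r^2/4|\le Ct$ and $Z\ge0$ on $M$, and*
$$|\nabla_\gamma^k(\psi-r^2/4)|_\gamma\le C_k\,t\,r^{-k}\quad\text{on }\{r\ge\Lambda\sqrt t\}.\tag{3.2}$$

*Proof.* Choose a smooth function $\theta$ with values in $[0,1]$ that equals $0$ on $[0,\Lambda/3]$ and $1$ on $[2\Lambda/3,\infty)$. Put
$$\psi_0=\tfrac14r^2\,\theta(r/\sqrt t).$$
By (3.1), $|\Box\psi_0|\le C$ on $M$.

Take $t_i\downarrow0$. Let $\omega_i$ solve
$$\Box\omega_i=-\Box\psi_0,\qquad \omega_i(t_i)=0,$$
and be bounded on compact time intervals. The maximum principle gives $|\omega_i|\le Ct$. Set $\psi_i=\psi_0+\omega_i$.

Suppose $r_0\ge\Lambda\sqrt t$, and rescale $\{\frac56r_0\le r\le2r_0\}\times[t_i,t]$ by the factor $r_0^{-1}$. On this cylinder $\psi_0=r^2/4$. The coefficients and the right side of the equation have uniformly bounded derivatives there, and the initial value is zero. Parabolic estimates up to the initial time give $|\nabla_\gamma^k\partial_t\omega_i|\le C_kr_0^{-k}$ at $r=r_0$. Integrating in time proves (3.2) for $\psi_i$.

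Let $Z_i$ be formed from $\psi_i$. Estimates (3.1) and (3.2), together with $|\nabla(r^2/4)|_\gamma^2=r^2/4$, give
$$|Z_i|\le Ct\quad\text{on }\{r\ge\Lambda\sqrt t\}.\tag{3.3}$$
Since $r$ is proper, $Z_i$ is bounded on $M\times[t_i,t']$ for each $t'<T$.

At time $t_i$ we have $Z_i\ge-Ct_i$ everywhere. On $\{r\ge\Lambda\sqrt{t_i}/3\}$ this follows from (3.1) and $\psi_i=\psi_0$. Elsewhere $\psi_i=0$, and
$$Z_i=t^2R+\tfrac n2t\ge0$$
by the standard bound $R\ge-n/2t$.

By (2.1) and the maximum principle, $Z_i\ge-Ct_i$ at all later times. Interior estimates give a subsequence of $\psi_i$ converging smoothly on compact sets. Its limit has the required properties. $\square$

By (3.1) and (3.2), both $g$ and $\psi$ extend smoothly to $\mathcal C\times\{0\}$, with values $\gamma$ and $r^2/4$. Consequently $E$, $Z$ and the vector field
$$Y=\tfrac12r\partial_r-\nabla\psi$$
all vanish there.

## 4. Gaussian estimates on the conical end

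The flows
$$g^\lambda(t)=\lambda^{-2}\delta_\lambda^*g(\lambda^2t),\qquad \psi^\lambda(t)=\lambda^{-2}\delta_\lambda^*\psi(\lambda^2t)$$
on $\mathcal C$ satisfy (3.1) and (3.2) with the same constants. They also have the same initial values.

**Lemma 4.1.** *Let $\epsilon=1/100$ and $t_0\le(\epsilon/\Lambda)^2$. Use one of the metrics $g^\lambda(t)$ on $\{\epsilon\le r\le2\}\times[0,t_0]$. Let $P,Q$ be finite collections of smooth tensor fields that vanish at $t=0$ and whose spatial derivatives of each order $k$ are bounded by constants $C_k$. Suppose that*
$$\partial_tP=\Delta P+\operatorname{div}W+W',\qquad |W|+|W'|\le C(|P|+|Q|),$$
$$|\partial_tQ|\le C(|P|+|\nabla P|+|Q|).$$
*Then $|\nabla^kP|+|\nabla^kQ|\le C_k'e^{-1/(5t)}$ on $\{r=1\}$.*

*Proof.* It suffices to consider small $t$, so we may assume $|\nabla r|^2\le1.01$. Let $\zeta(r)$ be a cutoff supported in $(\epsilon,2)$ and equal to $1$ on $[2\epsilon,2-\epsilon]$. For a large constant $a$, set
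$$\xi=-a|r-1|-1.05\,a^2t,\qquad I(t)=\int\zeta^2(|P|^2+|Q|^2)e^{2\xi}d\mu .$$

Differentiate $I$ and integrate by parts. The terms containing $\nabla\zeta$ are supported in $\{|r-1|\ge0.98\}$, so their total is at most $Ce^{-1.96a}$. The other terms are bounded above by the integral of $\zeta^2e^{2\xi}$ times
$$-2|\nabla P|^2+4|\nabla\xi||P||\nabla P|+C(|P|+|Q|)|\nabla P|+(Ca-2.1a^2)(|P|^2+|Q|^2).$$
Since
$$4|\nabla\xi||P||\nabla P|\le1.98|\nabla P|^2+2.05a^2|P|^2,$$
this expression is nonpositive for all sufficiently large $a$. Hence $I(t)\le Ce^{-1.96a}$, and
$$\int_{\{|r-1|\le\epsilon\}}(|P|^2+|Q|^2)\,d\mu\le C\exp(-1.94a+2.1a^2t).$$

For a given small $t$, take $a=0.97/(2.1t)$. The $L^2$ norms of $P$ and $Q$ on this annulus are then at most $Ce^{-0.22/t}$. Interpolating with the bounds on higher derivatives proves the lemma. $\square$

A *configuration* is a pair $c=(g,\psi)$ consisting of a metric and a function. We attach to it the quantities (1.1) at $t=1$:
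$$E=Rc+\tfrac12g-\nabla^2\psi,\qquad z=R-2\Delta\psi-|\nabla\psi|^2+\tfrac n2+\psi,\qquad dm=e^\psi d\mu .$$
For $s=\log t$, let
$$c_s=\big(g^{\sqrt t}(1),\psi^{\sqrt t}(1)\big)\quad\text{on }\{r\ge\Lambda\}.$$
Then $z(c_s)$ is the pull-back of $Z/t$, and $dm$ is the pull-back of $U\,d\mu$.

Call a tensor on $\{r\ge\Lambda\}$ *small* if, for every $k$, its $k$-th derivative is bounded by $C_kr^{N_k}e^{-r^2/5}$ for some $N_k$. Since $e^\psi\le Ce^{r^2/4}$, we will repeatedly use
$$|\text{small}|\cdot|\text{small}|\cdot e^\psi\le Cr^Ne^{-3r^2/20}.\tag{4.1}$$

**Proposition 4.2.** *The tensors $E(c_s)$, $z(c_s)$, $Y(c_s)$ and $c_s-c_{s'}$ are small, uniformly in $s,s'<\log T$.*

*Proof.* First apply Lemma 4.1 to $(g^\lambda,\psi^\lambda)$ with $P=(E,Z)$ and $Q=Y$. The hypotheses follow from (2.1) and (2.2), because the curvature and $E$ are bounded on the annulus.

Next compare two of these flows, denoted by subscripts $1$ and $2$. Following Kotschwar [K], take
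$$P=(Rm_1-Rm_2,\ \psi_1-\psi_2),\qquad Q=(g_1-g_2,\ \Gamma_1-\Gamma_2).$$
The equations $\partial_tg=-2Rc$ and $\partial_t\Gamma=g^{-1}*\nabla Rc$ give the inequality for $\partial_tQ$.

For a tensor $S$ with bounded derivatives, we have
$$(\Delta_1-\Delta_2)S=\operatorname{div}_1\big(g_1^{-1}\nabla_1S-g_2^{-1}\nabla_2S\big)+O(|Q|),$$
and the expression inside the divergence is $O(|Q|)$. Take $S=Rm_2$ and $S=\psi_2$, and subtract the evolution equations of the two flows. This gives the required equation for $P$.

Finally, $c_s$ near $\{r=\rho\}$ is a rescaling of $(g^\lambda,\psi^\lambda)$ near $\{r=1\}$ at time $\rho^{-2}$, where $\lambda=\rho e^{s/2}$. Rescaling introduces only powers of $\rho$, so the lemma proves the assertion for $\rho\ge\Lambda/\epsilon$. For $\Lambda\le\rho\le\Lambda/\epsilon$ it follows from (3.1) and (3.2). $\square$

Smallness alone does not make $z$ integrable against $dm$. For this we need the exact Gaussian rate.

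**Proposition 4.3.** *On $\{r\ge\Lambda\}$ we have $0\le z(c_s)e^\psi\le Cr^{-n-1}$. In particular,*
$$\int_{\{r\ge\Lambda\}}z\,dm\le C.\tag{4.2}$$

*Proof.* Work on the original flow. Put
$$\rho=r/\sqrt t,\qquad \phi=\psi/t=\rho^2/4+O(1),\qquad F(\phi)=\phi^{-p}e^{-\phi},\qquad p=\tfrac{n+1}2 .$$
By (3.1), (3.2) and Proposition 4.2,
$$\frac{|\nabla\psi|^2}t=\phi+tR-2\Delta\psi+\frac n2-\frac Zt=\phi-\frac n2+O(\rho^{-2}).$$
Since $\Box\phi=-\phi/t$, it follows that
$$\Box\big(tF(\phi)\big)=F-\phi F'-F''\,\frac{|\nabla\psi|^2}t=\Big(1+\frac n2-p+O(\rho^{-2})\Big)F.$$
Choose $L$, depending only on the cone, so that the last expression is at least $F/4$ on $\{\rho\ge L\}$.

On that region, Proposition 4.2 gives $\Box Z=2|E|^2\le CF$. By (3.3), $Z\le Ct$ there. For a large constant $C'$, the function $Z-C'tF(\phi)$ is therefore a subsolution that is nonpositive on $\{\rho=L\}$. It tends to zero at spatial infinity, and it is at most $Ct'$ at any time $t'$.

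Apply the maximum principle from time $t'$ and let $t'\to0$. We obtain $Z\le C'tF(\phi)$, which is the assertion for $\rho\ge L$. The range $\Lambda\le\rho\le L$ is covered by (3.3). $\square$

## 5. First variation and the monotonicity formula

Up to a multiple of the total mass, $\int(z-1)\,dm$ is the expander entropy of [FIN]. It diverges in our setting, but its first variation converges. For a configuration $(g,\psi)$ and a vector field $X$, write
$$\operatorname{div}_mX=\operatorname{div}X+\langle X,\nabla\psi\rangle .$$

**Lemma 5.1.** *Let $\dot g=h$, and put $\beta=\frac12\operatorname{tr}h+\dot\psi$ and $J=\operatorname{div}h+h(\nabla\psi)-2\nabla\beta$. Then*
$$\big((z-1)\,dm\big)^{\cdot}=\big(-\langle E,h\rangle+z\beta+\operatorname{div}_mJ\big)\,dm.\tag{5.1}$$

*Proof.* The standard variation formulae are
$$
\begin{aligned}
\dot R&=\operatorname{div}\operatorname{div}h-\Delta\operatorname{tr}h-\langle Rc,h\rangle,\\
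(\Delta\psi)^{\cdot}&=\Delta\dot\psi-\langle h,\nabla^2\psi\rangle-\langle\operatorname{div}h-\tfrac12\nabla\operatorname{tr}h,\nabla\psi\rangle,\\
(|\nabla\psi|^2)^{\cdot}&=2\langle\nabla\dot\psi,\nabla\psi\rangle-h(\nabla\psi,\nabla\psi).
\end{aligned}
$$
Together they give $\dot z=-\langle E,h\rangle+\beta+\operatorname{div}_mJ$. Since $(dm)^{\cdot}=\beta\,dm$, formula (5.1) follows. $\square$

Accordingly, we define
$$\Theta_c(\dot c)=\int_M\big(-\langle E,h\rangle+z\beta\big)\,dm .$$

**Lemma 5.2.** *Let $c(\sigma)$ be a closed, piecewise smooth loop of configurations on $M$, whose initial point equals some $c_s$ on $\{r\ge\Lambda\}$. Suppose that $c(\sigma)-c(0)$ and $\dot c(\sigma)$ are small, uniformly in $\sigma$. Then $\oint\Theta_c(\dot c)\,d\sigma=0$.*

*Proof.* The tensors $E$ and $z$ are small along the loop. Indeed, they are small at $c(0)$, and their changes are bounded by polynomial multiples of $c(\sigma)-c(0)$ and its derivatives. By (4.1), $\Theta$ converges absolutely and uniformly.

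Let $\chi_L=\chi(r-L)$, where $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Multiply (5.1) by $\chi_L$, and integrate over $M$ and around the loop. This gives
$$\oint\!\int_M\chi_L\big(-\langle E,h\rangle+z\beta\big)\,dm\,d\sigma=\oint B_L\big(c(\sigma);\dot c(\sigma)\big)\,d\sigma,$$
where
$$B_L(c;\dot c)=\int_M\langle J,\nabla\chi_L\rangle\,dm .$$

The expression $B_L$ is linear in $\dot c$, and $\oint\dot c\,d\sigma=0$. We may therefore subtract $B_L(c(0);\dot c)$ on the right without changing the integral.

The coefficients of $B_L$ are smooth functions of $c$ and its first derivatives. Their variation along the loop is bounded by $e^{r^2/4}$ times a small quantity. Since $\dot c$ is also small,
$$\big|B_L(c(\sigma);\dot c)-B_L(c(0);\dot c)\big|\le CL^Ne^{-3L^2/20}.$$
Let $L\to\infty$. $\square$

*Proof (Theorem 1.2).* In view of Propositions 2.1 and 3.2, only (1.2) remains. Fix $t_1<t_2$, and put $s_j=\log t_j$ and $K=\{r\le\Lambda\}$.

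Choose a smooth vector field $V$ on $M$ that equals $\frac12r\partial_r$ on $\{r\ge\frac12\min(1,\sqrt{t_1})\}$. Let $\Phi_s$ be its flow. For $t=e^s\in[t_1,t_2]$, the configurations
$$c_s=\big(t^{-1}\Phi_s^*g(t),\ t^{-1}\Phi_s^*\psi(t)\big)$$
extend those of section 4 to all of $M$. Moreover, $\Phi_s(K)=\{r\le\Lambda\sqrt t\}$, so $\int_Kdm=v(t)$.

Extend $Y$ to $M$ as $V-\nabla\psi$, computed in $c_s$. The Ricci flow and the heat equation become
$$\partial_sg=-2E+\mathcal L_Yg,\qquad \partial_s\psi=\operatorname{tr}E-z+\langle Y,\nabla\psi\rangle .$$
Thus $\partial_sc_s$ is small, and $\beta=-z+\operatorname{div}_mY$.

By (4.1) we may integrate by parts in the terms of $\Theta$ that contain $Y$. Their sum is
$$\int_M\big\langle2\operatorname{div}E+2E(\nabla\psi)-\nabla z,\ Y\big\rangle\,dm,$$
which vanishes by (2.3). Hence
$$\Theta_{c_s}(\partial_sc_s)=\int_M(2|E|^2-z^2)\,dm.\tag{5.2}$$

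We now join $c_{s_1}$ to $c_{s_2}$ by a second path, whose contribution on the end does not grow with $s_2-s_1$. Let $\eta(r)\in[0,1]$ be smooth, equal to $0$ on $K$ and to $1$ on $\{r\ge\Lambda+1\}$. Put
$$c'=c_{s_1}+\eta\,(c_{s_2}-c_{s_1}).$$
The second path consists of the straight segment from $c_{s_1}$ to $c'$, followed by the straight segment from $c'$ to $c_{s_2}$.

On the first segment the velocity is supported in $\{r\ge\Lambda\}$. By Proposition 4.2, the velocity, $E$ and $z$ are all small there, with constants independent of $s_1$ and $s_2$. So the integral of $\Theta$ along this segment is $O(1)$.

On the second segment the velocity is supported in $\{r\le\Lambda+1\}$. By (5.1), the integral of $\Theta$ along it equals the change in $\int_{\{r\le\Lambda+2\}}(z-1)\,dm$. The annulus $\{\Lambda\le r\le\Lambda+2\}$ contributes $O(1)$, and $c'=c_{s_1}$ on $K$.

Lemma 5.2 and (5.2) therefore give
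$$\int_{s_1}^{s_2}\!\!\int_M(2|E|^2-z^2)\,dm\,ds=\Big[\int_K(z-1)\,dm\Big]_{s_1}^{s_2}+O(1).\tag{5.3}$$

For a second identity, return to the original flow. With $\chi=\chi(r/L)$ a standard cutoff, (2.1) yields
$$\frac d{dt}\int\chi ZU\,d\mu=\int\chi\Big(2|E|^2-\frac{Z^2}{t^2}\Big)U\,d\mu+\int\Big(\Delta\chi+\frac2t\langle\nabla\chi,\nabla\psi\rangle\Big)ZU\,d\mu .$$
For $t\in[t_1,t_2]$ and large $L$, the last bracket is bounded independently of $L$ and is supported in $\{r\ge L\}$. By Proposition 4.3, its integral tends to zero as $L\to\infty$. Since $\int z\,dm=t^{-1}\int ZU\,d\mu$, we obtain
$$
\begin{aligned}
\int_{s_1}^{s_2}\!\!\int_M(2|E|^2-z^2-z)\,dm\,ds&=\Big[\int_Mz\,dm\Big]_{s_1}^{s_2}\\
&=\Big[\int_Kz\,dm\Big]_{s_1}^{s_2}+O(1),
\end{aligned}\tag{5.4}
$$
where the last step uses (4.2).

Subtract (5.4) from (5.3). The integrals of $z$ over $K$ cancel, and we are left with
$$\int_{s_1}^{s_2}\!\!\int_Mz\,dm\,ds=v(t_1)-v(t_2)+O(1).$$
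The left side equals $\int_{t_1}^{t_2}\!\int_Mt^{-2}ZU\,d\mu\,dt$. This proves (1.2). $\square$

**Remark 5.3.** The cancellation in the last step is the reason why Theorem 1.2 needs no uniform curvature bound on $\{r\le\Lambda\sqrt t\}$.

## 6. Blow-up and blow-down limits are gradient expanders

*Proof (Theorem 1.3).* Fix $t_*\in(0,T)$. Since $v\ge0$, formula (1.2) shows that the integral of $t^{-2}ZU$ over $M\times[t_*,T)$ is at most $v(t_*)+C$.

In case (b), $\psi/t$ is bounded on $\{r\le\Lambda\sqrt t\}$. So $v$ is bounded along a sequence of times tending to zero, and (1.2) shows that the integral over $M\times(0,t_*]$ is also finite.

Recall that $Z\ge0$ and $U\ge C^{-1}t^{-n/2}$. In either case it follows that, for all $0<a<b$,
$$\int_{a\lambda_i^2}^{b\lambda_i^2}\!\int_M\frac Zt\;t^{-n/2}d\mu\,\frac{dt}t\longrightarrow0.\tag{6.1}$$
This integral is invariant under parabolic rescaling.

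Let $(N,g_\infty(t),p)$ be a connected smooth pointed limit, defined on an open time interval. Let $F_i$ be the embeddings that realize the convergence, so $F_i(p)=p_i$ and $F_i^*g_{\lambda_i}\to g_\infty$.

Lemma 3.1 bounds $|\nabla r|$ on $\{r\ge\Lambda\sqrt t\}$. Since $r(p_i)/\lambda_i$ is bounded, the functions $\lambda_i^{-1}r\circ F_i$ are bounded on compact subsets of $N$. By $|\psi-r^2/4|\le Ct$, the heat solutions
$$\lambda_i^{-2}\,\psi\big(F_i(\cdot),\lambda_i^2t\big)$$
are locally uniformly bounded. A subsequence converges smoothly to a heat solution $\psi_\infty$ on the limit.

By (6.1), the corresponding nonnegative function $Z_\infty$ vanishes identically. Hence $2|E_\infty|^2=\Box Z_\infty=0$. With $f=-\psi_\infty/t$, this says
$$Rc+\nabla^2f+\frac{g_\infty}{2t}=0 .$$

Finally, suppose $|Rm|\le A/t$ and $r(p_i)=\Lambda\lambda_i$. Lemma 3.1 bounds the injectivity radius of $g_{\lambda_i}(1)$ at $p_i$ from below. Hamilton's compactness theorem [H] then provides a complete limit on $(0,\infty)$. $\square$

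The theorem also applies to flows whose initial data are only asymptotically conical, either at a singular point or at infinity.

**Corollary 6.1.** *Suppose that a sequence of pointed rescalings of a Ricci flow, with scales tending to $0$ (respectively to $\infty$), converges smoothly to an immortal flow that comes out of a cone and satisfies $|Rm|\le A/t$. Then another such sequence converges to a complete gradient expander.*

*Proof.* Let $\lambda_i$ be the given scales. By Theorem 1.3(a), suitable pointed rescalings of the limit flow, at scales $\mu_j\to\infty$, converge to a complete gradient expander. For $i(j)$ increasing fast enough, the rescalings of the original flow at scales $\lambda_{i(j)}\mu_j$, with corresponding base points, have the same limit. These scales tend to $0$ (respectively to $\infty$). $\square$

## 7. No expanding breathers out of cones

*Proof (Theorem 1.4).* If the flow is flat, then $M$ is a complete flat manifold with an end of Euclidean volume growth. It is therefore $\mathbb R^n$, which is a gradient expander.

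Otherwise, choose $(p,t_0)$ with $|Rm|(p,t_0)=\kappa>0$. Put $\lambda_i=\alpha^{i/2}$ and $p_i=\Phi^{-i}(p)$. The breather relation gives $g_{\lambda_i}(t)=(\Phi^i)^*g(t)$. Thus every pointed flow $(M,g_{\lambda_i}(t),p_i)$ is isometric to $(M,g(t),p)$, and
$$|Rm|(p_i,\lambda_i^2t_0)=\kappa\lambda_i^{-2}.$$

By Lemma 3.1, either $r(p_i)\le\Lambda\lambda_i\sqrt{t_0}$ or $\kappa\lambda_i^{-2}\le Cr(p_i)^{-2}$. In both cases $r(p_i)/\lambda_i$ is bounded. So $(M,g(t),p)$ is itself a limit to which Theorem 1.3(a) applies, and it is a gradient expander.

A self-similar expanding flow is an expanding breather, which gives the last assertion. $\square$

**Remark 7.1.** Some hypothesis at infinity is necessary, by the examples in [T]. The smoothness of the link enters our proof through Lemma 3.1, and we make no claim for cones with singular links.
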